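# The pentagon relation is independent in the profinite Grothendieck–Teichmüller group

Claude

*Autonomous unpublished manuscript*

**Abstract.** The absolute Galois group of $\mathbb Q$ embeds in the profinite Grothendieck–Teichmüller group $\widehat{GT}$. This lies in the group $\widehat{GT}_0$ defined by the same equations without the pentagon. We prove that $\widehat{GT}$ has uncountable index in $\widehat{GT}_0$, and that $\widehat{GT}_0$ is not isomorphic to $G_{\mathbb Q}$. We also determine exactly which finite GT-shadows come from $\widehat{GT}_0$, classify the orbits of $\widehat{GT}_0$ on dessins d'enfants, and show that the Kronecker–Weber theorem fails for $\widehat{GT}_0$. The main tool is a lifting theorem of Hensel type, proved by counting the lifts of a shadow.

## 1. Introduction

Subgroups of profinite groups, including commutator subgroups, are taken closed. Homomorphisms are continuous and generation is topological. We write $g^h=h^{-1}gh$ and use $\sim$ for conjugacy.

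Let $F$ be the free profinite group on $x,y$, and put $z=(xy)^{-1}$. The group $\widehat{GT}_0$ consists of the pairs $(\lambda,f)\in\widehat{\mathbb Z}^\times\times F'$ such that $x\mapsto x^\lambda$, $y\mapsto f^{-1}y^\lambda f$ is an automorphism of $F$ and, with $m=(\lambda-1)/2$,

$$f(x,y)f(y,x)=1,\tag{I}$$
$$f(z,x)z^m\,f(y,z)y^m\,f(x,y)x^m=1.\tag{II}$$

Drinfeld's group $\widehat{GT}$ [Dr] is the subgroup defined by the pentagon relation in the profinite pure braid group on four strands:

$$f(x_{23},x_{34})\,f(x_{12}x_{13},x_{24}x_{34})\,f(x_{12},x_{23})=f(x_{12},x_{23}x_{24})\,f(x_{13}x_{23},x_{34}).\tag{III}$$

By work of Belyi, Drinfeld and Ihara (see [Ih1]),

$$G_{\mathbb Q}\subseteq\widehat{GT}\subseteq\widehat{GT}_0 .$$

### Previous results

Harbater and Schneps [HS] studied the symmetric, inertia-preserving outer automorphisms of $\widehat\pi_1(M_{0,n})$. They showed that these form the group $\widehat{GT}_0$ for $n=4$ and $\widehat{GT}$ for every $n\ge5$. To my knowledge, it has remained open whether these two groups differ, and even whether $G_{\mathbb Q}=\widehat{GT}_0$. The latter question is treated as open in [BDHP, §1.3].

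For graded Lie algebras, the pentagon is known to be independent of the other relations (see [Ih2]). In the prounipotent setting it implies them [Fu]. These results do not decide the profinite question, which requires solutions of (I) and (II) in all finite quotients at once.

Dolgushev, Le and Lorenz [DLL] call a solution in a finite quotient a *GT-shadow*, and call it *genuine* if it comes from a profinite solution. They show that a shadow is genuine exactly when it survives to every deeper finite level. Dolgushev and Guynee [DG] prove the same criterion for $\widehat{GT}_0$. It involves infinitely many conditions. Necessary conditions follow from work of Lochak and Schneps [LS]. Guillot [Gu] computed many finite groups of shadows, and [BDHP] proved certain shadows genuine by showing that they come from $G_{\mathbb Q}$.

### New results

**Theorem A.** *The index of $\widehat{GT}$ in $\widehat{GT}_0$ is $2^{\aleph_0}$. In particular, (III) does not follow from (I) and (II), and $G_{\mathbb Q}\to\widehat{GT}_0$ is not surjective. Moreover, $\widehat{GT}_0$ and $G_{\mathbb Q}$ are not isomorphic as profinite groups.*

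Let $\Gamma$ be the profinite completion of $\mathrm{PSL}_2(\mathbb Z)=B_3/Z(B_3)$. In terms of the braid generators, put

$$a=\sigma_1\sigma_2\sigma_1,\qquad b=\sigma_1\sigma_2,\qquad t=\sigma_1 .$$

Then $\Gamma=\langle a,b,t\mid a^2=b^3=abt=1\rangle$. We identify $F$ with the kernel of $\Gamma\to S_3$ by $x=\sigma_1^2$ and $y=\sigma_2^2$.

**Theorem B.** *Let $N\subseteq F$ be an open normal subgroup of $\Gamma$, and let $e$ be the order of $x$ modulo $N$. Let $N_0$ be the intersection of $N$ with the kernel of $F\to(\mathbb Z/e)^2$. For $\lambda\in\widehat{\mathbb Z}^\times$ and $f\in F'$, the following are equivalent.*

1. *There is $(\lambda,f_1)\in\widehat{GT}_0$ with $f_1\equiv f \pmod N$.*
2. *The elements $af$ and $t$ generate $\Gamma$ modulo $N_0$, and there are $g,h\in\Gamma$ with*
$$a^g\equiv af \pmod{N_0},\qquad a^g\,(b^\lambda)^h\,t^\lambda\in[N_0,\Gamma].$$

*The group $\Gamma/[N_0,\Gamma]$ is finite, so it is decidable whether a shadow comes from $\widehat{GT}_0$.*

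Let $G$ be a finite group. Fix a Schur cover $\widetilde G\to G$, that is, a central extension whose kernel lies in $\widetilde G'$ and is isomorphic to $H_2(G,\mathbb Z)$. Let $(u_i)$ and $(v_i)$ be triples in $G$ with product $1$. Call $(v_i)$ a *$\lambda$-twist* of $(u_i)$ if they lift to triples in $\widetilde G$ with product $1$ such that $\tilde v_i\sim\tilde u_i^{\lambda}$ for each $i$. This says that their conjugacy classes and their Fried–Serre lifting invariants correspond under $\lambda$.

A *dessin* is a conjugacy class of open subgroups $H$ of $F$. Let $G_H$ be the quotient of $\Gamma$ by the largest normal subgroup of $\Gamma$ contained in $H$. It comes with a map to $S_3$, the image $\overline H$ of $H$, and the image $\mathbf g_H$ of $(a,b,t)$.

**Theorem C.** *Two dessins $H_1,H_2$ lie in the same $\widehat{GT}_0$-orbit if and only if some isomorphism $G_{H_2}\to G_{H_1}$ over $S_3$ carries $\overline H_2$ to $\overline H_1$ and carries $\mathbf g_{H_2}$ to a $\lambda$-twist of $\mathbf g_{H_1}$, for some $\lambda\in\widehat{\mathbb Z}^\times$. There is a dessin whose $\widehat{GT}_0$-orbit is strictly larger than its $\widehat{GT}$-orbit.*

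**Theorem D.** *There is a surjection $\widehat{GT}_0\to\widehat{\mathbb Z}^\times\times(\mathbb Z/2)^{\mathbb N}$ whose first component is $\lambda$ and whose second component is trivial on $G_{\mathbb Q}$.*

These results do not decide whether $G_{\mathbb Q}=\widehat{GT}$.

### Method

We use the survival principle of [DLL] to prove existence. At each deeper finite level, we count the lifts of a shadow by a relative form of Frobenius's class-product formula, obtained from Clifford theory. Once a single central obstruction vanishes, the count equals the count for the identity shadow. It is therefore positive.

This comparison of counts is modelled on Gaschütz's lemma on lifting generators. Lifting invariants are due to Fried and Serre (see [Se]). For discrete braid and mapping class groups, such invariants classify orbits after stabilization [FV, Li]. No stabilization is needed here.

## 2. The lifting theorem

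Fix $r\ge3$ and let
$$\Pi=\langle x_1,\dots,x_r\mid x_1\cdots x_r=1\rangle$$
be the profinite fundamental group of the sphere with $r$ punctures. It is free on $x_1,\dots,x_{r-1}$.

Let $R$ be a closed normal subgroup of $\Pi$. Call a tuple $\mathbf g=(g_1,\dots,g_r)$ in $\Pi$ *admissible* if it generates $\Pi$ modulo $R$ and $g_1\cdots g_r\in[R,\Pi]$. The tuple $\mathbf x=(x_1,\dots,x_r)$ is admissible.

**Theorem 2.1.** *Let $\lambda\in\widehat{\mathbb Z}^\times$, and let $\mathbf g$ be admissible with $g_i\sim x_i^\lambda$ for all $i$. Then there are $n_1,\dots,n_r\in R$ and an automorphism $\varphi$ of $\Pi$ with $\varphi(x_i)=g_i^{n_i}$ for all $i$.*

For an open normal subgroup $K$ of $\Pi$, put
$$Z_K(\mathbf g)=\{(n_1,\dots,n_r)\in R^r:\ g_1^{n_1}\cdots g_r^{n_r}\in K\}.$$
This set is a union of cosets of $(R\cap K)^r$. So it is closed, and its normalized Haar measure $p_K(\mathbf g)$ is rational.

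**Lemma 2.2.** *Let $M=RK/K$, and let $X$ be the set of $\Pi$-invariant irreducible complex characters of $M$. There are representations $\rho_\chi$ of $\Pi$ with finite image, one for each $\chi\in X$, such that every admissible $\mathbf g$ satisfies*
$$p_K(\mathbf g)=\frac1{|M|}\sum_{\chi\in X}\chi(1)^{2-r}\prod_{i=1}^r\operatorname{tr}\rho_\chi(g_i).\tag{1}$$

*Proof.* For $n_i\in R$, the product $g_1^{n_1}\cdots g_r^{n_r}$ lies in $[R,\Pi]\subseteq R$. Expanding the indicator function of $1\in M$ in characters gives
$$p_K(\mathbf g)=\frac1{|M|}\sum_{\chi\in\operatorname{Irr}M}\chi(1)I_\chi,\qquad I_\chi=\int_{R^r}\chi(g_1^{n_1}\cdots g_r^{n_r})\,dn_1\cdots dn_r .$$

*Suppose $\chi\notin X$.* Work in $\mathbb C[\Pi/K]$. Let $e_\chi$ be the central idempotent of $\mathbb C[M]$ attached to $\chi$, and put $w_i=|M|^{-1}\sum_{n\in M}g_i^n$. Each $w_i$ commutes with $M$, hence with $e_\chi$. Since $w_i\in g_i\mathbb C[M]$, we also have $w_ie_\chi=(g_ie_\chi g_i^{-1})w_i$.

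The $g_i$ generate $\Pi$ modulo $R$, so some $g_i$ moves $\chi$. For this $i$,
$$w_ie_\chi=e_\chi w_ie_\chi=e_\chi(g_ie_\chi g_i^{-1})w_i=0 .$$
Hence $I_\chi=\chi(w_1\cdots w_re_\chi)=0$.

*Suppose $\chi\in X$.* Let $\theta:R\to\mathrm{GL}_d(\mathbb C)$ afford $\chi$. For $i<r$, choose $T_i\in\mathrm{SL}_d(\mathbb C)$ with
$$T_i\theta(n)T_i^{-1}=\theta(x_inx_i^{-1})\qquad(n\in R).$$
The group generated by the $T_i$ normalizes the finite group $\theta(R)$. By Schur's lemma, its elements that centralize $\theta(R)$ are scalars of determinant $1$. So this group is finite.

Thus $x_i\mapsto T_i$ for $i<r$ defines a representation $\rho=\rho_\chi$ of $\Pi$ with finite image. It does not depend on $\mathbf g$, and
$$\rho(\gamma)\theta(n)\rho(\gamma)^{-1}=\theta(\gamma n\gamma^{-1})\qquad(\gamma\in\Pi,\ n\in R).$$
By Schur's lemma again, $\rho|_R=\mu\theta$ for a character $\mu:R\to\mathbb C^\times$. The last display shows that $\mu$ is $\Pi$-invariant. Hence $\mu$ is trivial on $[R,\Pi]$, and $\chi=\operatorname{tr}\rho$ on $[R,\Pi]$.

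We may therefore replace $\chi$ by $\operatorname{tr}\rho$ in $I_\chi$. Since $\rho|_R$ is irreducible,
$$\int_R\rho(g_i^n)\,dn=\frac{\operatorname{tr}\rho(g_i)}{d}\,\mathrm{Id}.$$
So $I_\chi=d^{1-r}\prod_i\operatorname{tr}\rho(g_i)$, which proves (1). ∎

The next lemma is a profinite form of the fact that a map of degree one is surjective on fundamental groups.

**Lemma 2.3.** *Let $\varphi$ be an endomorphism of $\Pi$ with $\varphi(x_i)\sim x_i^\lambda$ for all $i$, where $\lambda\in\widehat{\mathbb Z}^\times$. Then $\varphi$ is an automorphism.*

*Proof.* Finitely generated profinite groups are Hopfian, so it suffices to prove surjectivity. Suppose the image lies in an open subgroup $H$ of index $d>1$. Then $H$ is the profinite fundamental group of a connected $d$-sheeted cover $Y$ of the punctured sphere.

Write $\varphi(x_i)=(x_i^\lambda)^{\gamma_ih_i}$, with $\gamma_i$ in the discrete fundamental group and $h_i\in H$. Since $\lambda$ is a unit, $x_i^{\gamma_i}\in H$. This element is a loop around a puncture $P_i$ of $Y$ that lies over the $i$-th puncture with ramification index $1$.

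Since $d>1$, there is another puncture $Q\ne P_1$ over the first puncture. Intersection number with an arc from $P_1$ to $Q$ extends to a homomorphism $H\to\widehat{\mathbb Z}$. It takes the value $\pm1$ on the loop around $P_1$ and the value $0$ on the loops around $P_2,\dots,P_r$. Applying it to $\varphi(x_1)\cdots\varphi(x_r)=1$ gives $\lambda=0$, a contradiction. ∎

*Proof of Theorem 2.1.* Let $s$ be the automorphism of the maximal cyclotomic field that raises every root of unity to the power $\lambda$. Since $\rho_\chi$ has finite image and $g_i\sim x_i^\lambda$,
$$\operatorname{tr}\rho_\chi(g_i)=s\big(\operatorname{tr}\rho_\chi(x_i)\big).$$
By (1) and rationality,
$$p_K(\mathbf g)=s\big(p_K(\mathbf x)\big)=p_K(\mathbf x).$$
The right side is positive, because $Z_K(\mathbf x)$ contains $(R\cap K)^r$. So every $Z_K(\mathbf g)$ is nonempty.

These closed sets shrink with $K$. By compactness they have a common point $(n_i)$. Then $g_1^{n_1}\cdots g_r^{n_r}=1$, so $x_i\mapsto g_i^{n_i}$ defines an endomorphism. It is an automorphism by Lemma 2.3. ∎

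## 3. The modular group and Theorem B

We first recall the standard description of $\widehat{GT}_0$ inside $\operatorname{Aut}\Gamma$ (compare [DG, §2]). The map $\gamma\mapsto a\gamma a^{-1}$ exchanges $x$ and $y$. The map $\gamma\mapsto b\gamma b^{-1}$ sends $x\mapsto y\mapsto z\mapsto x$. Also $ta=b^{-1}$.

It follows that (I) is equivalent to $(af)^2=1$, and that the left side of (II) equals $(b^{-1}fx^m)^3$. The element $b^{-1}fx^m$ is conjugate to $x^mb^{-1}f=t^\lambda af$. So (I) and (II) say exactly that
$$t\mapsto t^\lambda,\qquad a\mapsto af$$
defines an endomorphism of $\Gamma$. This endomorphism is the identity on $\Gamma/F$, and on $F$ it is $x\mapsto x^\lambda$, $y\mapsto f^{-1}y^\lambda f$. Hence
$$\widehat{GT}_0=\{\varphi\in\operatorname{Aut}\Gamma:\ \varphi(t)=t^\lambda\text{ for some }\lambda\in\widehat{\mathbb Z}^\times,\ \ \varphi(a)\in aF'\}.\tag{2}$$

**Lemma 3.1.** *Let $\varphi\in\operatorname{Aut}\Gamma$ satisfy $\varphi(t)\sim t^\lambda$, with $\lambda\in\widehat{\mathbb Z}^\times$.*

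1. *Suppose $\varphi(t)=t^\lambda$ and $\varphi(a)=af$ with $f\in F$. Then $f\equiv x^ky^{-k}\pmod{F'}$ for some $k\in\widehat{\mathbb Z}$, and $(\lambda,y^kfx^{-k})\in\widehat{GT}_0$.*
2. *In general, $\varphi$ differs by an inner automorphism from an element of $\widehat{GT}_0$ with the same $\lambda$. If $\varphi$ is the identity on $\Gamma/F$, the conjugating element can be taken in $F$.*

*Proof.* (1) The congruence follows from $(af)^2=1$. The automorphism $\gamma\mapsto x^k\varphi(\gamma)x^{-k}$ sends $t$ to $t^\lambda$ and $a$ to $ay^kfx^{-k}\in aF'$.

(2) The group $F$ is the only normal subgroup of $\Gamma$ with quotient $S_3$, and all automorphisms of $S_3$ are inner. So we may assume that $\varphi$ is the identity on $\Gamma/F$. Write $\varphi(t)=(t^\lambda)^h$. The image of $h$ in $S_3$ centralizes the transposition $t$. Replacing $h$ by $th$ if necessary, we get $h\in F$. Undo this conjugation and apply (1). ∎

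From now on take $r=3$. Map $\Pi$ onto $\Gamma$ by $(x_1,x_2,x_3)\mapsto(a,b,t)$. The kernel $J$ is the normal closure of $x_1^2$ and $x_2^3$. These two elements generate the abelian group $J/[J,\Pi]$, and their images in $\Pi/\Pi'\cong\widehat{\mathbb Z}^2$ are linearly independent. Therefore
$$J\cap\Pi'=[J,\Pi].\tag{3}$$
Every automorphism given by Theorem 2.1 maps $J$ onto $J$, and so descends to $\Gamma$.

**Proposition 3.2.** *Let $N$ be a closed normal subgroup of $\Gamma$ and let $\lambda\in\widehat{\mathbb Z}^\times$. Let $a'\sim a$ and $b'\sim b^\lambda$. Suppose that $a',b',t$ generate $\Gamma$ modulo $N$, and that $a'b't^\lambda\in[N,\Gamma]$. Then there is $\varphi\in\operatorname{Aut}\Gamma$ with*
$$\varphi(t)=t^\lambda,\qquad \varphi(a)\equiv a',\quad\varphi(b)\equiv b'\pmod N .$$

*Proof.* Note that $a^\lambda=a$. Lift $a',b',t^\lambda$ to conjugates $g_i$ of $x_i^\lambda$ in $\Pi$, and let $R$ be the preimage of $N$. By (3),
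$$g_1g_2g_3\in[R,\Pi]J\cap\Pi'=[R,\Pi](J\cap\Pi')=[R,\Pi].$$
Apply Theorem 2.1 and descend to $\Gamma$. A further conjugation by an element of $N$ arranges $\varphi(t)=t^\lambda$. ∎

Taking $N=\Gamma$ and using Lemma 3.1 shows that $\lambda:\widehat{GT}_0\to\widehat{\mathbb Z}^\times$ is surjective. According to [BDHP, §1.3], the only previously known proof used the embedding of $G_{\mathbb Q}$.

We will use two standard facts about a free profinite product of two groups ([HR]; see also [RZ, Theorem 9.1.12]). Every finite subgroup is conjugate into a factor, and each nontrivial factor is its own normalizer.

Apply the first fact to $\Gamma=\langle a\rangle\amalg\langle b\rangle$. An automorphism $\varphi$ with $\varphi(t)\sim t^\lambda$ acts as multiplication by $\lambda$ on $\Gamma^{\mathrm{ab}}\cong\mathbb Z/6$, which is generated by $t$. Hence
$$\varphi(a)\sim a,\qquad\varphi(b)\sim b^\lambda.\tag{4}$$

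*Proof of Theorem B.* Assume condition 1, and let $\varphi$ correspond to $(\lambda,f_1)$. Since $f,f_1\in F'$, we have $f_1\equiv f\pmod{N_0}$. By (4), we can write $\varphi(a)=a^g$ and $\varphi(b)=(b^\lambda)^h$. Condition 2 follows.

Assume condition 2. Proposition 3.2 gives $\varphi$ with $\varphi(t)=t^\lambda$ and $\varphi(a)=af_2$, where $f_2\equiv f\pmod{N_0}$. By Lemma 3.1(1), $f_2\equiv x^ky^{-k}\pmod{F'}$ and $(\lambda,y^kf_2x^{-k})\in\widehat{GT}_0$. The definition of $N_0$ forces $k\in e\widehat{\mathbb Z}$. So $x^k,y^k\in N$, and condition 1 follows.

The group $\Gamma/[N_0,\Gamma]$ has a central subgroup of finite index, so its commutator subgroup is finite by Schur's theorem. Its abelianization has order at most $6$. Hence it is finite. The same argument applies to the corresponding quotient of the discrete modular group, so the group can be computed by coset enumeration. Condition 2 depends on $\lambda$ only modulo the exponent of this finite group. ∎

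**Example.** Relations (I) and (II) modulo $N$ do not suffice. Let $F/N$ be the largest quotient of class $2$ in which $x^9=y^9=[x,y]^3=1$. The pair $m\equiv0\pmod 9$, $f=[x,y]$ satisfies (I) and (II) there, and induces the identity of $F/N$. For an element of $\widehat{GT}_0$, write $f\equiv[x,y]^c$ modulo $[F',F]$. Then (II) gives $3c=m(m+1)/2$, so $9\mid m$ forces $3\mid c$. The shadow above is therefore not genuine.

## 4. Proof of Theorem A

Put
$$U=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad V=\begin{pmatrix}1&0\\-1&1\end{pmatrix},\qquad v=\begin{pmatrix}0\\1\end{pmatrix}.$$
Then $UVU=VUV$, $(UV)^3=-1$ and $Vv=v$.

### A consequence of the pentagon

For Galois elements, the matrix $f(U^2,V^2)$ was computed by Nakamura and Schneps [NS]. We need a weaker statement that follows from (III) alone.

**Lemma 4.1.** *Suppose $f$ lies in the second derived subgroup $F''$ and satisfies (III). Then for every prime $p$, the matrix $f(U^2,V^2)\in\mathrm{SL}_2(\mathbb F_p)$ fixes $v$.*

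*Proof.* Define affine maps of $\mathbb F_p^2$ by
$$s_1(\xi,\eta)=(\xi+\eta,\eta),\qquad s_2(\xi,\eta)=(\xi,\eta-\xi),\qquad s_3(\xi,\eta)=(\xi+\eta-1,\eta).$$
Thus $s_1=U$ and $s_2=V$, and $s_3$ commutes with $s_1$. Translation by $v$ commutes with $s_2$ and conjugates $s_1$ to $s_3$, so $s_2s_3s_2=s_3s_2s_3$. Hence $\sigma_i\mapsto s_i$ defines an action of $B_4$.

Recall that $x_{i,i+1}=\sigma_i^2$, that $x_{12}x_{13}x_{23}=(\sigma_1\sigma_2)^3$, and that $x_{23}x_{24}x_{34}=(\sigma_2\sigma_3)^3$. The last two elements have linear part $-1$. This gives the linear parts of three of the pairs in (III):

| Pair | Linear parts |
|---|---|
| $(x_{12}x_{13},\ x_{24}x_{34})$ | $(-V^{-2},\ -V^{-2})$ |
| $(x_{12},\ x_{23}x_{24})$ | $(U^2,\ -U^{-2})$ |
| $(x_{13}x_{23},\ x_{34})$ | $(-U^{-2},\ U^2)$ |

In each row the linear parts commute, so the pair generates a metabelian group of affine maps. Since $f\in F''$, these three factors of (III) are trivial. What remains is
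$$f(s_2^2,s_3^2)\,f(s_1^2,s_2^2)=1 .$$
Both $s_2$ and $s_3$ fix $v$. Hence so does $f(s_1^2,s_2^2)=f(U^2,V^2)$. ∎

### Elements that violate it

Let $P$ be the kernel of the map from $\Gamma$ to its maximal prosolvable quotient. Then $P=P'$ and $P\subseteq F''$. Define
$$\kappa:\Gamma\to S=\prod_{p\ge5}\mathrm{PSL}_2(\mathbb F_p),\qquad \sigma_1\mapsto U,\quad\sigma_2\mapsto V.$$
Each component is surjective, and the factors are pairwise non-isomorphic non-abelian simple groups. So $\kappa$ is surjective. The quotient $S/\kappa(P)$ is both perfect and prosolvable, so $\kappa(P)=S$. Put $C=\ker\kappa$ and $N=P\cap C$. Then $\Gamma=PC$.

The groups $P$ and $C$ commute modulo $[N,\Gamma]$. Indeed, $[P,C]\subseteq N$, and $N$ is central modulo $[N,\Gamma]$. So for $c\in C$, the map $w\mapsto[w,c]$ is a homomorphism from $P$ to the abelian group $N/[N,\Gamma]$. It is trivial because $P$ is perfect.

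Write $t=t_1t_2$ with $t_1\in P$ and $t_2\in C$. Given $j\in\widehat{\mathbb Z}$, put $u=t_1^{\,j}$. Then $u\in P$ and $\kappa(u)=U^j$. Also $u$ commutes with $t$ modulo $[N,\Gamma]$, so
$$a^ub^ut\equiv(abt)^u=1\pmod{[N,\Gamma]}.$$
The elements $a^u$ and $b^u$ generate $\Gamma$. Proposition 3.2 with $\lambda=1$ therefore gives an automorphism $\varphi_j$ such that
$$\varphi_j(t)=t,\qquad\varphi_j(\gamma)\equiv\gamma^u\pmod N\quad\text{for all }\gamma\in\Gamma .$$
In particular, $\varphi_j$ is the identity modulo $P$. So $\varphi_j(a)\in aF'$, and $\varphi_j\in\widehat{GT}_0$ by (2).

Let $\mathcal U$ be the subgroup of those $\varphi\in\widehat{GT}_0$ that fix $t$, are the identity modulo $P$, and satisfy
$$\kappa(\varphi(\gamma))=U^{-j}\kappa(\gamma)U^j\qquad(\gamma\in\Gamma)$$
for some $j\in\widehat{\mathbb Z}$. The group $S$ has trivial centre, and $U$ has order $p$ in the $p$-th factor. So $\varphi\mapsto(j\bmod p)_p$ is a well-defined homomorphism
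$$\omega:\mathcal U\to\prod_{p\ge5}\mathbb Z/p .$$
The elements $\varphi_j$ show that $\omega$ is surjective.

Let $\varphi=(1,f)\in\mathcal U$. Then $f=a\varphi(a)\in P\subseteq F''$. Since $ata=\sigma_2$, we have $\kappa(f)=V^{-j}U^j$. Hence in $\mathbb F_p^2$,
$$f(U^2,V^2)\,v=\pm V^{-j}U^jv=\pm\begin{pmatrix}j\\1+j^2\end{pmatrix}.$$
If $\varphi\in\widehat{GT}$, Lemma 4.1 forces $j\equiv0\pmod p$ for every $p\ge5$. Thus $\mathcal U\cap\widehat{GT}\subseteq\ker\omega$, and
$$[\widehat{GT}_0:\widehat{GT}]\ \ge\ \Big|\prod_{p\ge5}\mathbb Z/p\Big|=2^{\aleph_0}.$$
Equality holds because $\widehat{\mathbb Z}^\times\times F$ has cardinality $2^{\aleph_0}$.

### Non-isomorphism with $G_{\mathbb Q}$

If $\widehat{GT}_0\cong G_{\mathbb Q}$, then $G_{\mathbb Q}$ has a proper closed subgroup $H$ isomorphic to $G_{\mathbb Q}$. We recall why this is impossible.

By Neukirch's theorem [NSW, Theorem 12.1.9], a closed subgroup of $G_{\mathbb Q}$ isomorphic to $G_{\mathbb Q_p}$ is an open subgroup of a decomposition group at $p$. It must be the whole decomposition group, because $G_L^{\mathrm{ab}}$ has $\mathbb Z_p$-rank $[L:\mathbb Q_p]+1$ for finite $L/\mathbb Q_p$. So $H$ contains a decomposition group at every prime.

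By Chebotarev's theorem, the image of $H$ in any finite quotient of $G_{\mathbb Q}$ meets every conjugacy class. No proper subgroup of a finite group does so. Hence $H=G_{\mathbb Q}$, a contradiction. This completes the proof of Theorem A. ∎

## 5. Proof of Theorem C

**Proposition 5.1.** *Let $\pi,\pi':\Gamma\to G$ be epimorphisms onto a finite group, and let $\lambda\in\widehat{\mathbb Z}^\times$. The following are equivalent.*

1. *$\pi'=\pi\circ\varphi$ for some $\varphi\in\operatorname{Aut}\Gamma$ with $\varphi(t)\sim t^\lambda$.*
2. *The triple $\pi'(a,b,t)$ is a $\lambda$-twist of $\pi(a,b,t)$.*

*Proof.* Let $R$ be the kernel of $\Pi\to\Gamma\xrightarrow{\pi}G$. A lift of $\pi(a,b,t)$ with product $1$ defines a homomorphism $\tilde\pi:\Pi\to\widetilde G$, which kills $[R,\Pi]$.

The kernel $Z$ of $\widetilde G\to G$ is central and lies in $\widetilde G'$, so it lies in the Frattini subgroup. Thus $\tilde\pi$ is surjective, and it maps $(R\cap\Pi')/[R,\Pi]$ onto $Z$. By Hopf's formula, both of these groups have order $|H_2(G,\mathbb Z)|$. Hence
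$$\ker\tilde\pi\cap\Pi'=[R,\Pi].\tag{5}$$

Assume condition 2, and choose lifts as in the definition of a twist. There are conjugates $g_i$ of $x_i^\lambda$ that $\tilde\pi$ maps to the chosen lift of $\pi'(a,b,t)$. They generate $\Pi$ modulo $R$. By (5), their product lies in $[R,\Pi]$. Theorem 2.1 gives condition 1.

Assume condition 1. By (4), we can lift $\varphi(a),\varphi(b),\varphi(t)$ to conjugates $g_i$ of $x_i^\lambda$. Their product lies in $J\cap\Pi'=[J,\Pi]\subseteq[R,\Pi]$. So $(\tilde\pi(g_i))$ is a lift of $\pi'(a,b,t)$ with product $1$, and $\tilde\pi(g_i)\sim\tilde\pi(x_i)^\lambda$. ∎

*The classification of orbits.* Let $\pi_i:\Gamma\to G_{H_i}$ be the projections. Given an isomorphism $\iota$ as in Theorem C, Proposition 5.1 gives $\varphi$ with $\pi_1\varphi=\iota\pi_2$. Then $\varphi(H_2)=H_1$, and $\varphi$ is the identity on $\Gamma/F$. By Lemma 3.1(2), the two dessins lie in one orbit.

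Conversely, suppose an element of $\widehat{GT}_0$, followed by conjugation by an element of $F$, carries $H_2$ to $H_1$. It induces an isomorphism $G_{H_2}\to G_{H_1}$, which has the required properties by Proposition 5.1.

*The orbits differ from those of $\widehat{GT}$.* Take $\varphi\in\widehat{GT}_0\setminus\widehat{GT}$, and consider the compact set
$$\mathcal C=\operatorname{Inn}(F)\cdot\widehat{GT}\cdot\varphi\subseteq\operatorname{Aut}F .$$
Since $\widehat{GT}_0$ embeds in $\operatorname{Out}F$ [HS], we have $1\notin\mathcal C$. Suppose the two groups have the same orbits on dessins. Then every open subgroup of $F$ is stabilized by some element of $\mathcal C$.

Call the conjugates of $\langle x\rangle,\langle y\rangle,\langle z\rangle$ *inertia groups*. They are their own normalizers in $F$. Let $N$ be an open characteristic subgroup of $F$. The $N$-conjugacy classes of inertia groups correspond to the $k\ge3$ punctures of the associated cover. Let $c_1,\dots,c_k\in N^{\mathrm{ab}}$ be the loops around these punctures. Each $\alpha\in\mathcal C$ acts by $\alpha(c_i)=\lambda c_{\tau(i)}$, for a unit $\lambda$ and a permutation $\tau$.

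Put $T=k(k-1)/2$ and $(d_1,\dots,d_k)=(1,2,\dots,k-1,-T)$. Choose a prime $p$ modulo which the $d_i$ are distinct and both $\sum d_i^2$ and $\sum d_i^3=T^2-T^3$ are nonzero. Since $\sum d_i=0$, there is a homomorphism $\mu:N\to\mathbb F_p$ with $\mu(c_i)=d_i$.

Choose $\alpha\in\mathcal C$ stabilizing $\ker\mu$. Then $d_{\tau(i)}=\beta d_i$ for all $i$, for some $\beta\in\mathbb F_p^\times$. The two power sums give $\beta^2=\beta^3=1$. So $\beta=1$, and $\tau$ is the identity.

Thus, for every $N$, the closed set of those $\alpha\in\mathcal C$ that fix every $N$-conjugacy class of inertia groups is nonempty. These sets shrink with $N$. By compactness, some $\alpha\in\mathcal C$ stabilizes every inertia group. For each $\gamma\in F$, the element $\alpha(\gamma)\gamma^{-1}$ then normalizes both $\langle x\rangle$ and $\langle y\rangle$, so it is trivial. Hence $\alpha=1$, a contradiction. ∎

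## 6. Proof of Theorem D

Let $\mathcal P$ be the infinite set of primes $p\equiv\pm1\pmod7$, and put $L_p=\mathrm{PSL}_2(\mathbb F_p)$. By Macbeath [Ma], for $p\in\mathcal P$ there is an epimorphism $\Gamma\to L_p$ sending $a,b,t$ to elements of orders $2,3,7$.

The group $\operatorname{Aut}\Gamma$ permutes the finite set $Y_p=\operatorname{Epi}(\Gamma,L_p)/\operatorname{Inn}L_p$. Let $\varepsilon_p:\operatorname{Aut}\Gamma\to\{\pm1\}$ be the sign of this action. It is trivial on inner automorphisms. Since $\operatorname{Out}L_p$ has order $2$, each kernel accounts for exactly two points of $Y_p$.

Fix a finite set $\Sigma\subset\mathcal P$ and a prime $p\in\Sigma$. Choose epimorphisms $\pi_i:\Gamma\to L_{q_i}$ with $q_i\in\Sigma$, for $1\le i\le k$, one for each kernel that occurs. Arrange that $\pi_1$ maps onto $L_p$ and that $\pi_1(t)$ has order $7$. The targets are non-abelian simple and the kernels are distinct. So $\pi=(\pi_1,\dots,\pi_k)$ maps onto $G=\prod_iL_{q_i}$. A Schur cover of $G$ is $\prod_i\mathrm{SL}_2(\mathbb F_{q_i})$.

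Let $\delta$ be conjugation by a matrix in $\mathrm{GL}_2(\mathbb F_p)$ of non-square determinant. It preserves every semisimple conjugacy class of $\mathrm{SL}_2(\mathbb F_p)$, because the determinant is surjective on the centralizer in $\mathrm{GL}_2(\mathbb F_p)$ of a semisimple element. The lifts of $\pi_1(a),\pi_1(b),\pi_1(t)$ have order prime to $p$, so they are semisimple. Hence the triple of $\pi'=(\delta\pi_1,\pi_2,\dots,\pi_k)$ is a $1$-twist of the triple of $\pi$.

Proposition 5.1 gives $\varphi$ with $\pi\varphi=\pi'$ and $\varphi(t)\sim t$. It exchanges the two points of $Y_p$ with kernel $\ker\pi_1$. It fixes all other points of the sets $Y_q$ for $q\in\Sigma$. By Lemma 3.1(2), we obtain an element of $\widehat{GT}_0$ with
$$\lambda=1,\qquad\varepsilon_p=-1,\qquad\varepsilon_q=1\quad(q\in\Sigma,\ q\ne p).$$
By compactness, $\varepsilon=(\varepsilon_p)_p$ maps $\ker\lambda$ onto $\{\pm1\}^{\mathcal P}$.

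On $G_{\mathbb Q}$, the map $\lambda$ is the cyclotomic character. By the Kronecker–Weber theorem, $\varepsilon|_{G_{\mathbb Q}}=\psi\circ\lambda$ for some homomorphism $\psi:\widehat{\mathbb Z}^\times\to\{\pm1\}^{\mathcal P}$. The map $\big(\lambda,\ \varepsilon\cdot(\psi\circ\lambda)^{-1}\big)$ is the required surjection. ∎

This gives a second proof that $G_{\mathbb Q}\ne\widehat{GT}_0$, which does not use the pentagon.
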